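\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Fac}[Thm]{Fact}
\newtheorem{Claim}[Thm]{Claim}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Roman{THM}}
\newtheorem{COR}[THM]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\dvol}{d\mathrm{vol}}

\begin{document}

\title{\bf Hearing Ricci-flat K3 Surfaces,\\ Heat Invariants and Kummer Degenerations}
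\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the inverse spectral problem for Ricci-flat K3 surfaces. We first prove that a closed Riemannian manifold whose spectra on functions and on $1$-forms are those of a Ricci-flat K3 surface is again a Ricci-flat K3 surface.

Our main theorem provides a non-empty open subset of the moduli space whose members are {\it determined up to isometry} by these two spectra, among all closed Riemannian manifolds. Among the metrics on the K3 manifold, the spectrum on functions suffices. We also show that, away from a closed set of measure zero in the moduli space, only finitely many manifolds share the spectra of a given Ricci-flat K3 surface.

The proof takes place near a flat Kummer orbifold at the boundary of the moduli space. Using hyperK\"ahler rotation, we compute how its double eigenvalues split when the nodes are resolved, and we read off the periods from the splittings.
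\end{abstract}

\section{Introduction}

\subsection{Background}

For a closed Riemannian manifold, let $\Spec^0$ and $\Spec^1$ be the spectra, with multiplicities, of the Hodge Laplacian on functions and on $1$-forms. They do not determine the metric in general, not even for flat $4$-tori \cite{CS}. For two classical moduli spaces of Einstein metrics, however, they come close to doing so. A generic flat torus and a generic closed hyperbolic surface are determined by $\Spec^0$ within their moduli spaces (Wolpert \cite{Wol1,Wol2}), and isospectral sets of either kind are finite (cf.\ \cite{Wol1,McK}).

Comparison with {\it arbitrary} metrics is harder. The classical results, such as those of Patodi \cite{Pat} and Tanno \cite{Tan} on round spheres, concern constant curvature. Gordon, Schueth and Sutton \cite{GSS} remarked that outside constant curvature they knew of no metric which is even spectrally isolated among all metrics. For recent progress on $\C P^n$ among K\"ahler manifolds, see \cite{LX}.

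The next natural moduli space is that of Ricci-flat K3 surfaces. Here the question is also whether the Kaluza--Klein masses determine a Calabi--Yau compactification. In this context Rabad\'an and Shiu \cite[\S6]{RS} asked whether a manifold isospectral to a K3 surface has to be a K3 surface. They proposed to deduce this from the audibility of the Einstein condition and of the Betti numbers. But Hitchin's characterization of K3 surfaces \cite{Hit} requires the signature, which the Betti numbers do not give.

The finer problem is to hear the metric itself. Wolpert's arguments rest on the Poisson and Selberg formulas, which turn the spectrum into explicit functions on the moduli space. No such formula is available for K3 surfaces, whose individual eigenvalues have mostly been studied numerically (e.g., \cite{AAC}). To our knowledge, no Ricci-flat K3 surface was known to be determined by its spectrum, even among its own Ricci-flat deformations.

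\subsection{Outline of this paper}

Let $X$ be the smooth manifold underlying a K3 surface, and let $\cM^o$ be the $58$-dimensional moduli space of isometry classes of Ricci-flat metrics on $X$. We review it in \S\ref{sec:moduli}.

\subsubsection*{Hearing the holonomy}

In \S\ref{sec:heat} we prove the following.

\begin{THM}[$=$ Theorem \ref{thm:holonomy}]\label{I}
Let $g$ be a Ricci-flat metric on $X$.
\begin{enumerate}
\item A closed Riemannian manifold with the same $\Spec^0$ and $\Spec^1$ as $g$ is a Ricci-flat K3 surface.
\item A Riemannian metric on $X$ with the same $\Spec^0$ as $g$ is Ricci-flat.
\end{enumerate}
\end{THM}

Part (ii) is immediate from the classical heat invariants. The point of (i) is that $\int|W_+|^2|W_-|^2$ is a spectral invariant of Ricci-flat $4$-manifolds (Proposition \ref{prop:a4}).

\subsubsection*{Hearing the periods}

Here is our main theorem, proved in \S\ref{sec:kummer} and \S\ref{sec:periods}.

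\begin{THM}[$=$ Theorem \ref{thm:main}]\label{II}
There are a non-empty open subset $\mathcal{U}\subset\cM^o$ and an integer $N$ with the following property. If a Ricci-flat K3 surface has the same volume and the same first $N$ eigenvalues on functions as a member of $\mathcal{U}$, then the two are isometric.
\end{THM}

Since $\Spec^0$ determines the volume, Theorems \ref{I} and \ref{II} give:

\begin{COR}
Every member of $\mathcal{U}$ is determined up to isometry by $\Spec^0$ and $\Spec^1$ among all closed Riemannian manifolds, and by $\Spec^0$ among all Riemannian metrics on $X$.
\end{COR}

The set $\mathcal{U}$ lies near a flat orbifold $T^4/\pm1$, where $48$ of the $58$ moduli are the periods $\zeta_p\in\R^3$ of the sixteen vanishing spheres. Metrics in this region have been expanded in, e.g., \cite{KTZ,FXY}. We do not use such expansions, because a competitor may have spheres of very unequal sizes, holomorphic for sixteen different complex structures. Instead, we rotate the complex structure separately for each sphere. The derivative of an eigenvalue in $\zeta_p$ then becomes an integral over a small holomorphic curve, whose limit can be computed on the torus (Theorem \ref{thm:asymp}). A torus with complex multiplication by $\Q(\sqrt{-11})$ has enough double eigenvalues for their splittings to determine all the $\zeta_p$.

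\subsubsection*{Generic K3 surfaces}

In \S\ref{sec:generic} we pass to the whole moduli space by analyticity and compactness, in the spirit of \cite{McK,Wol2}.

\begin{THM}[$=$ Theorem \ref{thm:generic}]\label{IV}
There is a closed subset of measure zero in $\cM^o$ such that, for every $g$ outside it, only finitely many members of $\cM^o$ have the same $\Spec^0$ as $g$.
\end{THM}

By Theorem \ref{I}, such a $g$ is spectrally isolated among all metrics on $X$. We do {\it not} prove that ``finitely many'' can be replaced by ``one'' for generic $g$ outside $\mathcal{U}$, which would be the full analog of Wolpert's theorems. Nor do we know whether $\Spec^1$ can be omitted in Theorem \ref{I}(i).

\section{Moduli of Ricci-flat K3 surfaces}\label{sec:moduli}

We fix notation and recall the known results that we use. Laplacians are non-negative. The volume is denoted by $V$, and functions are normalized in $L^2(\dvol/V)$. The Green function $G$ has mean zero and satisfies $\Delta G(x,\cdot)=\delta_x-1/V$. Complex structures act on $1$-forms through the metric, and on all forms multiplicatively.

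\begin{Fac}[\cite{Hit}]\label{fac:hitchin}
Every Ricci-flat metric on $X$ is hyperK\"ahler. If a closed connected oriented Ricci-flat $4$-manifold is not flat and one half $W_\pm$ of its Weyl tensor vanishes, then its universal cover is a K3 surface.
\end{Fac}

Let $\Lambda=H^2(X,\Z)$. A {\it root} is a $\delta\in\Lambda$ with $\delta^2=-2$. A hyperK\"ahler structure $(I_a,\omega_a)_{a=1,2,3}$, with $\omega_a=g(I_a\cdot,\cdot)$, has the period $P=([\omega_1],[\omega_2],[\omega_3])$, which satisfies $P_a\cdot P_b=2V\delta_{ab}$. Let $\mathcal{P}$ be the connected component, containing the periods, of the set of all triples in $\Lambda_\R$ satisfying these relations for some $V>0$. We put
\[
\cT:=\mathcal{P}/SO(3),\qquad \cM:=O^+(\Lambda)\backslash\cT,
\]
where $O^+(\Lambda)$ is the stabilizer of $\mathcal{P}$ in $O(\Lambda)$. It acts properly discontinuously. The superscript $o$ denotes the locus where $P$ is orthogonal to no root. The complement of $\cT^o$ is a locally finite union of submanifolds of codimension $3$, so $\cT^o$ is connected.

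\begin{Fac}\label{fac:moduli}
\begin{enumerate}
\item {\rm (\cite{KT})} Each $P\in\mathcal{P}$ is the period of a hyperK\"ahler orbifold $X_P$, unique up to isomorphism, whose minimal resolution $\tilde X_P$ is a marked K3 surface. Its singularities are the ADE points given by the roots orthogonal to $P$. This identifies $\cM^o$ with the set of isometry classes of Ricci-flat metrics on $X$.
\item {\rm (\cite[Theorem 8]{KT}, \cite[Theorem 21]{Kob}, \cite[Proposition 6.7 and its proof]{OO})} Let $P_n\in\mathcal{P}^o$ converge to $P\in\mathcal{P}$. There are diffeomorphisms $f_n\colon\tilde X_P\to X_{P_n}$, respecting the markings up to reflections in the roots orthogonal to $P$, such that the pulled back hyperK\"ahler structures converge smoothly on compact subsets of the smooth part of $X_P$. The induced maps $X_{P_n}\to X_P$ realize Gromov--Hausdorff convergence.
\item {\rm (\cite[Theorems II, IV]{And})} A subset of $\cM^o$ with a positive lower bound on the volume and an upper bound on the diameter is relatively compact in $\cM$.
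\item {\rm (\cite{Koi}, \cite[Chapter 12]{Bes})} Locally on $\cT^o$, the metrics can be realized on $X$ so as to depend real analytically on the period, in any H\"older norm. Along a smooth path in $\mathcal{P}^o$, let $\alpha_a$ be the harmonic anti-self-dual form representing the projection of $\dot P_a$ to $P^\perp$. After pulling back by a path of diffeomorphisms,
\begin{equation}\label{eq:gdot}
\dot g=\frac{\dot V}{2V}\,g+\sum_a\alpha_a(\cdot,I_a\cdot).
\end{equation}
\end{enumerate}
\end{Fac}

The sum in \eqref{eq:gdot} is trace free. It is the variation of the metric induced pointwise by $\dot\omega_a=\alpha_a$.

In the situation of (ii), we call a sequence of functions $u_n$ on $X_{P_n}$ {\it tame} if the $u_n$ are bounded in $L^2$ and are linear combinations of eigenfunctions with uniformly bounded eigenvalues.

\begin{Fac}[\cite{CC}, \cite{LY}]\label{fac:analysis}
In the situation of Fact \ref{fac:moduli}(ii), the $j$-th eigenvalue of $X_{P_n}$ converges to that of $X_P$ for every $j$. After passing to a subsequence, orthonormal eigenfunctions converge uniformly to orthonormal eigenfunctions. For a tame sequence, $|u_n|+|\nabla u_n|$ is uniformly bounded. The Green functions satisfy $-C\le G_n(x,x')\le Cd(x,x')^{-2}$.
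\end{Fac}

By elliptic regularity, a convergent tame sequence converges smoothly on compact subsets of the smooth part. We also recall Cheng's inequality $\lambda_1\le C/\mathrm{diam}^2$ for $\Ric\ge0$ \cite{Che}. Together with Fact \ref{fac:moduli}(iii) it gives:

\begin{Lem}\label{lem:compact}
A subset of $\cM^o$ on which $V$ and $\lambda_1$ have positive lower bounds is relatively compact in $\cM$.
\end{Lem}

\section{Heat invariants}\label{sec:heat}

\subsection{Hearing the holonomy}

On a closed $4$-manifold, write $\Theta^q(t)\sim(4\pi t)^{-2}\sum_j a^q_jt^j$ for the heat trace on $q$-forms. We denote the scalar curvature by $s$ and use full tensor norms for curvature.

\begin{Prop}\label{prop:a4}
On a closed oriented Ricci-flat $4$-manifold,
\[
a^1_4-4a^0_4=\frac1{1008}\int|W_+|^2\,|W_-|^2\,\dvol .
\]
\end{Prop}

Quartic coefficients of this kind also appear in physics, as low energy limits of one-loop graviton amplitudes (cf.\ \cite{BKZ}). We give a direct proof by Gilkey's method of universal constants.

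\begin{proof}
Let $\Theta^+$ be the heat trace on self-dual $2$-forms. Their non-zero spectrum is that of the coexact $1$-forms, so $\Theta^1-4\Theta^0=\Theta^+-3\Theta^0+\text{const}$. The Laplacian on $\Lambda^+$ is $\nabla^*\nabla-U$. Both $U$ and the curvature $\Omega$ of $\Lambda^+$ are trace free and linear in $\psi:=W_+$, and
\begin{equation}\label{eq:traces}
\tr U^2=|\psi|^2,\qquad \tr\Omega_{ij}\Omega^{ij}=-2|\psi|^2 .
\end{equation}
The coefficient $a_4$ of an operator $\nabla^*\nabla-U$ is the integral of a universal combination of traces of contractions of monomials in $\Rm,\Omega,U$ and their derivatives \cite{Gil}. The monomials have weight $8$, where each factor counts $2$ and each derivative counts $1$. Those without $\Omega$ and $U$ add up to $3a_4^0$. Those with exactly one such factor have trace zero. Hence only monomials which are at least quadratic in $\psi$ remain.

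\smallskip
\noindent{\bf Step 1} (Monomials with derivatives).
We show that their integrals are universal multiples of $\int|\psi|^4$. Let $S^j_\pm$ be the symmetric powers of the half spin representations. Then $W_\pm\in S^4_\pm$, and $\nabla\psi\in S_+^5\otimes S^1_-$ by the Bianchi identity. Viewing $\psi$ as a trace free symmetric endomorphism of $\Lambda^+$, the Weitzenb\"ock formula says that $\nabla^*\nabla\psi$ is a non-zero constant times the trace free part of $\psi^2$. Every quartic invariant of $\psi$ is a multiple of $|\psi|^4$.

Consider a monomial with three factors and two derivatives. It vanishes if one factor is $W_-$, since $S^4_-\otimes S^1_-\otimes S^1_-$ has no invariant. Otherwise, integration by parts turns it into an invariant of $\psi\otimes\nabla\psi\otimes\nabla\psi$. These invariants form a one-dimensional space by the Clebsch--Gordan rule. The integral
\[
2\int\tr(\psi\,\nabla_i\psi\,\nabla^i\psi)=\int\tr(\psi^2\,\nabla^*\nabla\psi)
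\]
is a non-zero multiple of $\int|\psi|^4$. So the integrand on the left spans that space, and this case is settled.

A monomial with two factors and four derivatives becomes, by parts, a quadratic invariant of $\nabla^2\psi\in(S^6_+\oplus S^4_+)\otimes(S^2_-\oplus S^0_-)$. The three components other than $S^6_+\otimes S^2_-$ are determined by $[\nabla,\nabla]\psi$ and $\nabla^*\nabla\psi$, so they are quadratic in $\psi$. Hence the invariant is a combination of $|\nabla^2\psi|^2$ and $|\psi|^4$. Finally, $\int|\nabla^2\psi|^2$ differs from $\int|\nabla^*\nabla\psi|^2$ by monomials with three factors.

\smallskip
\noindent{\bf Step 2} (Monomials without derivatives).
There is no invariant linear in $W_-$, and the only quadratic one is $|W_-|^2$. Also, $\tr(U\Omega_{ij})$ has no invariant contraction. Therefore
\begin{equation}\label{eq:universal}
a^1_4-4a^0_4=\int\kappa_0|\psi|^4+\bigl(\kappa_1\tr U^2+\kappa_2\tr\Omega_{ij}\Omega^{ij}\bigr)|W_-|^2,
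\end{equation}
where $\kappa_1,\kappa_2$ are the same for all bundles with self-dual curvature. On a Ricci-flat K3 surface $\Theta^+=3\Theta^0$, so the left hand side vanishes. Applying \eqref{eq:universal} with the reversed orientation gives $\kappa_0=0$. A constant scalar $U$ multiplies the heat trace by $e^{tU}$, and $|\Rm|^2$ has the coefficient $\frac1{180}$ in $a_2^0$. Hence $\kappa_1=\frac1{360}$.

\smallskip
\noindent{\bf Step 3} (The constant $\kappa_2$).
Take $U=0$ and a line bundle of curvature $-\sqrt{-1}\,b\,\omega$ on a symmetric K\"ahler--Einstein surface. Then $\tr\Omega_{ij}\Omega^{ij}=-4b^2$. As $W_+$ is determined by $s$ and $\omega$, the coefficient of $b^2t^4$ in $(4\pi t)^2\Theta/V$ is $\kappa_3s^2-4\kappa_2|W_-|^2$, with $\kappa_3$ universal.

On the unit sphere the eigenvalues are $x^2-b^2-\frac14$ with multiplicity $2x$, for $x\in b+\frac12+\Z_{\ge0}$. The Euler--Maclaurin formula gives $t\Theta\sim e^{t/4}e^{-t(\beta^2+2b\beta)}$, where after expansion $\beta^j$ is replaced by the Bernoulli value $B_j(\frac12)$. Thus
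\[
t\Theta\sim\Bigl(1+\frac t3+\frac{t^2}{15}+\cdots\Bigr)-b^2t^2\Bigl(\frac16+\frac t{10}+\frac{3t^2}{70}+\cdots\Bigr)+O(b^4).
\]
On $S^2\times S^2$ we have $s=4$ and $|W_-|^2=\frac83$. Squaring the series, we get
\[
16\kappa_3-\tfrac{32}3\kappa_2=-\tfrac{11}{63}.
\]

On $\C P^2$ with $s=24$, put $h=b/4$. The eigenvalues are $4(x^2-h^2-1)$ with multiplicity $x(x^2-h^2)$, for $x\in h+\Z_{>0}$, and $V=\pi^2/2$. In the same way,
\[
(4\pi t)^2\Theta/V\sim e^{4t}(1+Y)e^{-Y},\qquad Y=4t(\beta^2+2h\beta),
\]
where now $\beta^j$ is replaced by $B_j(0)$ for even $j$ and by $0$ for odd $j$. The coefficient of $b^2$ is $-t^2e^{4t}(\frac13+\frac{8t}{15}+\frac{8t^2}{7}+\cdots)$. Since $W_-=0$, this gives $576\kappa_3=-\frac{208}{35}$.

Hence $\kappa_3=-\frac{13}{1260}$ and $\kappa_2=\frac1{1120}$. By \eqref{eq:traces}, the constant we want is $\frac1{360}-\frac2{1120}=\frac1{1008}$.
\end{proof}

\begin{Thm}\label{thm:holonomy}
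Let $g$ be a Ricci-flat metric on $X$. A closed Riemannian manifold $Y$ is a Ricci-flat K3 surface if either {\rm (i)} it has the same $\Spec^0$ and $\Spec^1$ as $g$, or {\rm (ii)} it is diffeomorphic to $X$ and has the same $\Spec^0$ as $g$.
\end{Thm}

\begin{proof}
In both cases $Y$ is connected and $4$-dimensional. By \cite{Pat,Gil},
\[
360a_2^0=\int5s^2-2|\Ric|^2+2|\Rm|^2,\qquad 360a^1_2=\int-40s^2+172|\Ric|^2-22|\Rm|^2 .
\]
With the Gauss--Bonnet formula $32\pi^2e(Y)=\int|\Rm|^2-4|\Ric|^2+s^2$ for the Euler number, these give
\begin{equation}\label{eq:a2}
360a_2^0=64\pi^2e(Y)+\int3s^2+6|\Ric|^2,\qquad 24(11a_2^0+a_2^1)=\int s^2+10|\Ric|^2 .
\end{equation}
The first identity settles case (ii).

In case (i), \eqref{eq:a2} shows that $Y$ is Ricci-flat with $e(Y)=24$. In particular it is not flat. Moreover $a_4^1-4a_4^0=0$ on $Y$, and hence on a connected oriented cover of degree at most $2$. By Proposition \ref{prop:a4}, $|W_+|^2|W_-|^2$ vanishes identically there. Einstein metrics are real analytic \cite[Theorem 5.26]{Bes}, so one of the two factors vanishes identically. By Fact \ref{fac:hitchin}, $Y$ is covered by a K3 surface, and the covering has degree one because $e(Y)=24$.
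\end{proof}

\subsection{Hearing the singularities}

\begin{Lem}\label{lem:orbifold}
Let $P\in\mathcal{P}$. If $X_P$ has the same $\Spec^0$ as a smooth Ricci-flat K3 surface, then it is smooth. If it has the same $\Spec^0$ as a flat orbifold $T/\pm1$, then $X_P=T'/\pm1$ for a flat torus $T'$ isospectral to $T$.
\end{Lem}

\begin{proof}
A singular point with group $H\subset SU(2)$ contributes $|H|^{-1}\sum_{h\ne1}(2-\tr h)^{-2}$ to the constant term of $\Theta^0$ \cite{DGGW}. The smooth part contributes $\frac1{90}$ times the orbifold Euler number $24-\sum(r_H+1-|H|^{-1})$, where $r_H$ is the rank of the root system. So the constant term is $\frac4{15}+\sum c(H)$, summed over the singular points, with
\[
c(H):=\frac1{|H|}\sum_{h\ne1}\frac1{(2-\tr h)^2}-\frac{r_H+1-|H|^{-1}}{90}.
\]
From $\sum_{j=1}^{n-1}\sin^{-4}(\pi j/n)=(n^2-1)(n^2+11)/45$ we obtain
\[
c(A_{n-1})=\frac{(n^2-1)(n^2+3)}{720n},\qquad c(D_{n+2})=\frac{16n^4+8n^2-3}{2880n}+\frac{11}{120}.
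\]
For $E_6,E_7,E_8$, the $8$, $6$, $12$ elements of trace $1$, $\sqrt2$, $\frac{1+\sqrt5}2$ respectively already give $c>\frac7{30}$. In particular $c$ is always positive, which proves the first assertion.

For $T/\pm1$ the constant term is $\frac12$, so in the second case $\sum c(H)=\frac7{30}$. Only $A_1,A_2,A_3,A_4,D_4$ have $c\le\frac7{30}$. If they occur $n_1,\dots,n_5$ times, then multiplying by $28800$ gives
\[
420n_1+1280n_2+2850n_3+5376n_4+4065n_5=6720 .
\]
Reduction modulo $2$ and $5$ gives $n_5=n_4=0$. Reduction modulo $3$, $4$ and $7$ then gives $n_2\in\{0,3\}$, $n_3\in\{0,2\}$ and $n_2=n_3$. Hence $X_P$ has sixteen nodes and no other singularity. It is therefore a quotient $T'/\pm1$ by \cite{Nik}, and it is flat because its orbifold Euler number is zero. The spectrum of a flat torus is obtained from that of its quotient by doubling the multiplicities of the positive eigenvalues.
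\end{proof}

\section{Eigenvalues near flat Kummer orbifolds}\label{sec:kummer}

\subsection{Setting and the statement}

Let $\Gamma\simeq\Z^4$ and $T:=\operatorname{Hom}(\Gamma,\R/2\pi\Z)$. A flat metric on $T$ is given by a positive definite quadratic form $\gamma$ on the cotangent space $\Gamma_\R$. The orbifold $K_\gamma:=T/\pm1$ has volume $V(\gamma)=\text{const}\cdot(\det\gamma)^{-1/2}$. Its non-constant eigenfunctions are
\[
u_k(x):=\sqrt2\cos k(x)\qquad(k\in(\Gamma\setminus0)/\pm1),
\]
with eigenvalues $\gamma(k)$. Its nodes form the group $T[2]$ of $2$-torsion points, whose characters are $\chi_m(p):=\cos m(p)$ for $m\in\Gamma/2\Gamma$.

Fix $\gamma_0$ and an orientation of $T$, and put $K:=K_{\gamma_0}$ and $V_0:=V(\gamma_0)$. Choose parallel hyperK\"ahler triples $\omega_a^\gamma$ depending analytically on $\gamma$ near $\gamma_0$. A marking of the resolution gives $\Lambda_\R=H^2(K,\R)\oplus\bigoplus_p\R\delta_p$, where the roots $\delta_p$ are the exceptional classes. For small $\zeta=(\zeta_p)\in(\R^3)^{T[2]}$ we put
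\begin{equation}\label{eq:chart}
P_b(\gamma,\zeta):=\sum_aR_{ba}\Bigl([\omega_a^\gamma]-\frac12\sum_p\zeta_{p,a}\delta_p\Bigr),\qquad
R:=\Bigl(1-\frac1{4V(\gamma)}\sum_p\zeta_p\,{}^t\zeta_p\Bigr)^{-1/2}.
\end{equation}
This is a point of $\mathcal{P}$ of volume $V(\gamma)$, with $P\cdot\delta_p=R\zeta_p$. The pair $(\gamma,\zeta)$ is a chart of $\cT$ around the period of $K$. The only roots orthogonal to that period are the $\pm\delta_p$. So in a small chart, $\cT^o$ is the locus where every $\zeta_p$ is non-zero.

For a tangent vector $\xi$ of $\cT^o$, the variation \eqref{eq:gdot} preserves the measure $\dvol/V$. The corresponding derivative of the Dirichlet form is
\begin{equation}\label{eq:B}
B_\xi(u,v):=-\frac1V\int\dot g(\nabla u,\nabla v)
=-\frac{\dot V}{2V^2}\int\langle du,dv\rangle+\frac1V\sum_a\int\alpha_a\wedge du\wedge I_adv .
\end{equation}
We write $B_y$ when $\xi$ is the variation $\dot\gamma=y$, and $B_{p,a}$ when $\xi=\partial/\partial\zeta_{p,a}$.

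Let $\lambda>0$ be a double eigenvalue of $K$, with eigenfunctions $u_k,u_{k'}$. For a unit vector $w\in\R^3$ put $I_w:=\sum w_aI_a$. The plane spanned by $k$ and $k'$ is a complex line for $I_w$ for a unique $w$ up to sign. With this $w$, we define
\[
Q_{k,k'}(\zeta):=\sum_{p}\chi_{k+k'}(p)\,|\zeta_p\times w|^2,
\]
\[
D(y):=\begin{pmatrix}y(k)&0\\0&y(k')\end{pmatrix},\qquad
M(\zeta):=\frac{\lambda}{8V_0}\begin{pmatrix}|\zeta|^2&2Q_{k,k'}(\zeta)\\2Q_{k,k'}(\zeta)&|\zeta|^2\end{pmatrix},
\]
where $|\zeta|^2=\sum_p|\zeta_p|^2$. For a simple eigenvalue with eigenfunction $u_k$, we let $D$ and $M$ be the upper left entries.

\begin{Thm}\label{thm:asymp}
Let $(\gamma_n,\zeta_n)\in\cT^o$ converge to $(\gamma_0,0)$, and let $X_n$ be the corresponding K3 surfaces. Let $\lambda>0$ be a simple or double eigenvalue of $K$. Take an orthonormal basis of the sum of the eigenspaces of $X_n$ whose eigenvalues tend to $\lambda$, and suppose that it converges to $u_k$ (resp., $(u_k,u_{k'})$). In this basis, the matrices of $B_y$, $B_{p,a}$ and $\Delta$ are respectively
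\begin{gather}
D(y)+o(1),\label{eq:By}\\
\frac{\partial M}{\partial\zeta_{p,a}}(\zeta_n)+o(|\zeta_n|),\label{eq:Bp}\\
D(\gamma_n)+M(\zeta_n)+o\bigl(|\gamma_n-\gamma_0|+|\zeta_n|^2\bigr).\label{eq:L}
\end{gather}
\end{Thm}

No condition is imposed on the relative sizes of the $\zeta_{n,p}$. The proof occupies the rest of this section, and we are free to pass to subsequences. We let $N_r$ be the $r$-neighborhood of the nodes in $K$, and use the same symbol for the corresponding subset of $X_n$ under $f_n$.

\begin{proof}[Proof of \eqref{eq:By}]
The classes of the forms $\alpha_a$ on $X_n$ converge to those of the flat family, so these forms are bounded in $L^2$. A subsequence converges smoothly away from the nodes to closed anti-self-dual $L^2$ forms. The limits extend to harmonic forms on $T$. Hence they are constant, and their classes show that they are the $\alpha_a$ of the flat family. The set $N_r$ contributes $O(r^2)$ to \eqref{eq:B}, by the gradient bound and the Cauchy--Schwarz inequality. So for convergent tame sequences, $B_y(u_n,v_n)$ tends to $V_0^{-1}\int_Ky(du,dv)$. On $u_k,u_{k'}$ this form has the matrix $D(y)$.
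\end{proof}

The same proof applies to any limit $(\gamma,0)$ in the chart.

\subsection{Variation along a root}

The following formula holds on every smooth hyperK\"ahler K3 surface. Let $\delta$ be a root, and let $\eta$ be the harmonic representative of its projection to $P^\perp$. We make the hyperK\"ahler rotation
\[
\nu:=\frac{P\cdot\delta}{|P\cdot\delta|},\qquad I:=I_\nu,\qquad\omega:=\sum\nu_a\omega_a .
\]
Then $\delta$ has type $(1,1)$ for $I$ and positive degree. By the Riemann--Roch theorem it is the class of an effective divisor $E$, of area $|E|=|P\cdot\delta|$. Let $\mu_E$ be its area measure.

\begin{Lem}\label{lem:curve}
For smooth functions $u,v$, put $\beta:=du\wedge I_adv$. Define the function $q$ by $\int dId\varphi\wedge\beta=\int\varphi q\,\dvol$ for all $\varphi$. Then
\begin{gather}
\int\eta\wedge\beta=\int_E\beta-\frac{|E|}{2V}\int\omega\wedge\beta+\int Gq\,d\mu_E,\label{eq:curve}\\
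|q|\le C\bigl(|\nabla^2u||\nabla^2v|+|\nabla u||\nabla\Delta v|\bigr),\label{eq:q}
\end{gather}
where $C$ is an absolute constant.
\end{Lem}

\begin{proof}
By the $\partial\bar\partial$-lemma, the current of integration is $[E]=\eta+\frac{|E|}{2V}\omega-dId\varphi$ for a distribution $\varphi$. We have $\eta\wedge\omega=0$ and $dId\varphi\wedge\omega=-\Delta\varphi\,\dvol$. Wedging with $\omega$ therefore gives $\Delta\varphi=\mu_E-|E|/V$. So we may take $\varphi=G\mu_E$, and pairing with $\beta$ gives \eqref{eq:curve}.

Put $\tau:=dI_adv$. Since $I$ acts trivially on $4$-forms,
\[
\int dId\varphi\wedge\beta=-\int Id\varphi\wedge du\wedge\tau=\int d\varphi\wedge Idu\wedge I\tau ,
\]
so $q\,\dvol=-d(Idu\wedge I\tau)$. The self-dual part of $\tau$ is $-\frac12(\Delta v)\omega_a$, and $I$ fixes anti-self-dual forms. Thus $I\tau=\tau+(\Delta v)\omega'$ with the parallel form $\omega'=\frac12(\omega_a-I\omega_a)$. As $\tau$ is closed,
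\[
q\,\dvol=-dIdu\wedge I\tau+Idu\wedge d\Delta v\wedge\omega',
\]
which proves \eqref{eq:q}.
\end{proof}

\subsection{Limits at the nodes}

We apply Lemma \ref{lem:curve} on $X_n$ to $\delta=\delta_p$ and to tame sequences $u_n\to u$, $v_n\to v$. We may assume that the vectors $\nu_n$ converge to some $\nu$. The limits $u,v$ are even trigonometric polynomials, and $I,\omega,\beta,q$ now denote the corresponding objects on $K$.

\begin{Claim}\label{cl:node}
If $x_n\in X_n$ converges to $p$, then $|\nabla u_n|(x_n)\to0$ and $(G_nq_n)(x_n)\to(Gq)(p)$.
\end{Claim}

\begin{proof}
Take a cut-off function $\varphi$ on $K$ which is $1$ on $N_r$ and $0$ outside $N_{2r}$, with $r|\nabla\varphi|+r^2|\nabla^2\varphi|\le C$, and regard it as a function on $X_n$. Choose a uniform constant $C_0$ such that $\hat G:=G_n(x_n,\cdot)+C_0\ge|G_n(x_n,\cdot)|$. Put $e:=|\nabla u_n|^2$. Integrating Bochner's formula $\Delta e=2\langle\nabla u_n,\nabla\Delta u_n\rangle-2|\nabla^2u_n|^2$ against $\varphi\hat G$, we obtain
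\[
e(x_n)+2\int\varphi\hat G|\nabla^2u_n|^2
=2\int\varphi\hat G\langle\nabla u_n,\nabla\Delta u_n\rangle+\frac1V\int\varphi e
-\int e\bigl(\hat G\Delta\varphi-2\langle\nabla\varphi,\nabla\hat G\rangle\bigr).
\]
The first two terms on the right are $O(r^2)$ by Fact \ref{fac:analysis} and Bishop's inequality. The last integrand is supported in $N_{2r}\setminus N_r$, where the metrics and the $u_n$ converge smoothly. For large $n$ we have there $\hat G\le Cr^{-2}$ and $|\nabla\hat G|\le Cr^{-3}$. We also have $e\le Cr^2$ there, because the gradient of the even function $u$ vanishes at every node. Therefore
\[
\limsup_{n\to\infty}\Bigl(e(x_n)+\int_{N_r}\hat G|\nabla^2u_n|^2\Bigr)\le Cr^2
\]
with $C$ independent of $r$. This gives the first assertion. The same estimate for $v_n$ and \eqref{eq:q} give $\limsup\int_{N_r}|G_n(x_n,\cdot)q_n|\le Cr^2$.

Outside $N_r$ we have $q_n\to q$ and $G_n(x_n,\cdot)\to G(p,\cdot)$ uniformly. Indeed, the Green functions subconverge by the bound in Fact \ref{fac:analysis} and elliptic regularity, and pairing with eigenfunctions identifies the limit. Letting $r\to0$ completes the proof.
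\end{proof}

\begin{proof}[Proof of \eqref{eq:Bp}]
The divisor $E_n$ has area $|R\zeta_{n,p}|\to0$. By the monotonicity formula, it is contained in $N_r$ for large $n$. Its part near a node $p'$ has class in $\Z\delta_{p'}$, and this class is non-zero unless that part is empty. Hence $E_n$ converges to $p$. By \eqref{eq:curve} and Claim \ref{cl:node},
\[
\mathcal{L}_a:=\lim_{n\to\infty}\frac1{|E_n|}\int\eta_n\wedge\beta_n=-\frac1{2V_0}\int_K\omega\wedge\beta+(Gq)(p).
\]
Write $\beta=\sum_{m\in\Gamma/\pm1}\cos m(x)\,\beta_m$ with constant $2$-forms $\beta_m$. Then
\[
q=-\sum_m\cos m(x)\,\langle*(m\wedge Im),\beta_m\rangle,\qquad *(m\wedge Im)=\tfrac12|m|^2\omega-(m\wedge Im)^-,
\]
where the superscript denotes the anti-self-dual part and $|\omega|^2=2$. The terms of $\mathcal{L}_a$ containing $\omega$ add up to $-\frac12\langle\omega,\beta(p)\rangle$, which is zero. Thus
\begin{equation}\label{eq:fourier}
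\mathcal{L}_a=\sum_{m\ne0}\chi_m(p)\frac{\langle(m\wedge Im)^-,\beta_m\rangle}{|m|^2}.
\end{equation}

Now let $u=u_k$ and $v=u_{k'}$ with $|k|^2=|k'|^2=\lambda$, allowing $k'=k$. For $\sigma=\pm1$ put $m=k-\sigma k'$ and $m'=k+\sigma k'$, which are orthogonal. The two Fourier coefficients of $\beta$ are $\beta_m=k\wedge I_a(\sigma k')$. Since $(\xi\wedge I_a\xi')^-$ is symmetric in the covectors $\xi,\xi'$,
\[
\beta_m^-=\tfrac14\bigl(m'\wedge I_am'-m\wedge I_am\bigr)^- .
\]
For any covector $\xi$,
\[
\langle(m\wedge Im)^-,\xi\wedge I_a\xi\rangle=\langle m,\xi\rangle\langle Im,I_a\xi\rangle+\langle I_am,\xi\rangle\langle Im,\xi\rangle-\tfrac12\nu_a|m|^2|\xi|^2 .
\]
Since $m'$ is a multiple of $I_wm$, the term of \eqref{eq:fourier} indexed by $m$ equals
\[
\tfrac14\chi_{k+k'}(p)\Bigl(|m'|^2\bigl((\nu\cdot w)w_a-\tfrac12\nu_a\bigr)-\tfrac12|m|^2\nu_a\Bigr).
\]
If $k'=k$, only $m=2k$, $m'=0$ occurs. Otherwise, both $|m|^2$ and $|m'|^2$ sum to $4\lambda$ over $\sigma$. Therefore
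\[
\mathcal{L}_a=-\tfrac12\lambda\nu_a\quad(k'=k),\qquad
\mathcal{L}_a=-\lambda\chi_{k+k'}(p)\bigl(\nu_a-(\nu\cdot w)w_a\bigr)\quad(k'\ne\pm k).
\]
By \eqref{eq:chart}, the vector $\partial/\partial\zeta_{p,a}$ has $\dot V=0$ and $\alpha_b=-\frac12R_{ba}\eta_n$. As $R\to1$, formula \eqref{eq:B} gives
\[
B_{p,a}(u_n,v_n)=-\frac{|\zeta_{n,p}|}{2V_0}\bigl(\mathcal{L}_a+o(1)\bigr).
\]
This is \eqref{eq:Bp}, because $\zeta_{n,p}/|\zeta_{n,p}|\to\nu$ and $|\zeta_p\times w|^2=|\zeta_p|^2-(\zeta_p\cdot w)^2$.
\end{proof}

\subsection{Integration along rays}

\begin{proof}[Proof of \eqref{eq:L}]
We integrate along the ray $(\gamma_n,t\zeta_n)$, $0<t\le1$. Note that Fact \ref{fac:analysis}, \eqref{eq:By} and \eqref{eq:Bp} apply to $(\gamma_n,t_n\zeta_n)$ for {\it every} sequence $t_n\in(0,1]$. In particular, for large $n$ the eigenvalues near $\lambda$ are separated from the others uniformly in $t$. For a simple eigenvalue, \eqref{eq:L} follows at once by integrating \eqref{eq:Bp}. For a double eigenvalue we have to check that the basis does not rotate along the ray.

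Realize the ray by metrics $g_t$ on $X_n$ satisfying \eqref{eq:gdot}. They have a common volume form, and $\|\dot g_t\|_{L^2}\le C|\zeta_n|$ by \eqref{eq:chart}. Transport the given basis from $t=1$ by requiring its derivative to be orthogonal to the two-dimensional spectral subspace, as in Kato \cite{Kat}. Let $L_n(t)$ and $B_n(t)$ be the matrices of $\Delta$ and $B_y$ in this basis, where $y$ is fixed with $y(k)\ne y(k')$. Then $\dot L_n(t)$ is the matrix of $B_\xi$, for $\xi$ tangent to the ray.

If $u$ is a basis vector, then $\|\dot u\|_{L^2}\le C|\zeta_n|$. To see this, we may assume by linearity that at the given time $u$ is an eigenfunction, with eigenvalue $\mu$. The coefficient of $\dot u$ along an eigenfunction $\phi_j$ outside the subspace is $B_\xi(u,\phi_j)/(\mu-\lambda_j)$, which is zero for constant $\phi_j$. Bessel's inequality gives
\[
\sum_{\lambda_j>0}\lambda_j^{-1}B_\xi(u,\phi_j)^2\le\|\dot g_t\|_{L^2}^2\sup|\nabla u|^2,
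\]
and $\lambda_j/(\mu-\lambda_j)^2$ is bounded, so the estimate follows.

Since $u$ is uniformly bounded, the mean of $u^4$ changes by $O(|\zeta_n|)$ along the ray. At $t=1$ it tends to $\frac32$. On $K$, the mean of $(cu_k+c'u_{k'})^4$ is $\frac32+3c^2c'^2$ when $c^2+c'^2=1$. Hence, for any $t_n$, every limit of the basis at time $t_n$ is a signed permutation of $(u_k,u_{k'})$.

Assume that $\zeta_n/|\zeta_n|\to z$. By \eqref{eq:By} and \eqref{eq:Bp}, the pair
\[
\Bigl(B_n(t),\ \frac{\dot L_n(t)}{2t|\zeta_n|^2}\Bigr)
\]
approaches, uniformly in $t$, the finite set of conjugates of $(D(y),M(z))$ by signed permutations. It is continuous in $t$, and at $t=1$ it tends to $(D(y),M(z))$. So it tends to $(D(y),M(z))$ uniformly in $t$. In particular,
\[
L_n(1)=L_n(0+)+M(\zeta_n)+o(|\zeta_n|^2).
\]

Finally, fix $n$ and let $t\to0$ along a subsequence. The basis converges on $K_{\gamma_n}$ to $(u_k,u_{k'})O_n$ for some $O_n\in O(2)$. Then $L_n(t)\to{}^tO_nD(\gamma_n)O_n$ and $B_n(t)\to{}^tO_nD(y)O_n$. The latter matrix is $D(y)+o(1)$ as $n\to\infty$, so $O_n$ is within $o(1)$ of a diagonal matrix. As $D(\gamma_0)$ is scalar, $L_n(0+)=D(\gamma_n)+o(|\gamma_n-\gamma_0|)$. This completes the proof of Theorem \ref{thm:asymp}.
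\end{proof}

\section{Recovering the periods from the spectrum}\label{sec:periods}

\subsection{A torus with complex multiplication}

Let $\F:=\Q(\sqrt{-11})$ and $\cO:=\Z[\theta]$, where $\theta=\frac{1+\sqrt{-11}}2$. The ring $\cO$ is a principal ideal domain with units $\pm1$, in which $2$ is prime. Its elements of norm $3$ are $\pm\theta,\pm\bar\theta$, and $\theta+\bar\theta=1$.

From now on $\Gamma:=\cO^2\subset\C^2$, and $\gamma_0$ is a positive definite Hermitian form of the shape $\gamma_0(k)=\ell(kk^*)$, where $\ell$ is an {\it injective} $\Q$-linear map from the Hermitian $2\times2$ matrices over $\F$ to $\R$. A very general positive definite Hermitian form is of this shape. A vector in an $\cO$-lattice is called primitive if it belongs to an $\cO$-basis.

\begin{Lem}\label{lem:torus}
Every flat $4$-torus isospectral to $(T,\gamma_0)$ is isometric to it.
\end{Lem}

\begin{proof}
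Let $(\Gamma',\gamma')$ be its dual lattice. Then $\rho:=\ell^{-1}\circ\gamma'$ is a quadratic map on $\Gamma'$. It takes the same values as $k\mapsto kk^*$ on $\Gamma$, with the same multiplicities. Its entries thus satisfy $\rho_{11}\rho_{22}=\rho_{12}\bar\rho_{12}$ as polynomials over $\F$. The semidefinite rational forms $\rho_{11}$ and $\rho_{22}$ are not proportional, and both take the value $1$.

If $\rho_{11}$ were irreducible over $\F$, then $\rho_{12}$ and hence $\rho_{22}$ would be multiples of it. So $\rho_{11}$ factors, and therefore $\rho_{11}=x_1\bar x_1$ for an $\F$-valued linear form $x_1$. Likewise $\rho_{22}=x_2\bar x_2$. By unique factorization, $\rho_{12}=x_1\bar x_2$ after conjugating the $x_i$ and multiplying them by elements of norm $1$ if necessary. Thus $(x_1,x_2)$ embeds $\Gamma'$ in $\F^2$ so that $\rho(k)=kk^*$.

For $v$ primitive in $\Gamma$, the planar lattices $\Gamma'\cap\F v$ and $\cO v$ have the same lengths with multiplicities. It is classical that they are then isometric. Hence $\Gamma'\cap\F v=\cO cv$ for some $c\in\F$ of norm $1$. It follows that $\Gamma'$ is an $\cO$-module, and that the {\it content} of any primitive vector of $\Gamma'$, i.e., the fractional ideal generated by its two coordinates, has norm $1$. After multiplying $\Gamma'$ by a scalar of norm $1$, we may assume that $(1,0)$ is primitive in $\Gamma'$.

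Let $v$ be primitive in $\Gamma'$, and let $\mathfrak p$ be a prime of $\cO$. The lattices $\Gamma$ and $\Gamma'$ agree outside a finite set of primes $S\ni\mathfrak p$. By the Chinese remainder theorem, some $v'\in\Gamma'$ is close to $v$ at $\mathfrak p$ and close to $(1,0)$ at the other primes of $S$. Divide $v'$ by an element of $\cO$, necessarily prime to $S$, to make it primitive in $\Gamma'$. Its content is then trivial away from $\mathfrak p$ and has norm $1$, so it is trivial at $\mathfrak p$ too. Hence the content of $v$ is trivial at $\mathfrak p$. Thus every primitive vector of $\Gamma'$ is a primitive vector of $\Gamma$, and $\Gamma'=\Gamma$.
\end{proof}

Since $\ell$ is injective, $\gamma_0(k)=\gamma_0(k')$ holds only if $k'=ck$ with $|c|=1$. So each primitive $v\in\Gamma$ gives a simple eigenvalue of $K$, with $k=v$. It also gives two double eigenvalues, with
\begin{equation}\label{eq:doublets}
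(k,k')=(\theta v,\bar\theta v)\quad\text{and}\quad(k,k')=(2\theta v,2\bar\theta v).
\end{equation}
Their characters $\chi_{k+k'}$ are $\chi_v$ and $1$ respectively. In both cases $k$ and $k'$ span the plane $\C v$.

The spectrum of $K$ does not see the orientation, so there are two charts \eqref{eq:chart} to consider. Let $J$ be the complex structure of $\Gamma_\R=\C^2$. We call the chart {\it positive} if $J$ commutes with the $I_a$. The vector $w$ of the plane $\C v$ is then given by $I_wv=Jv$, and $\C v\mapsto w$ is the standard identification $\C P^1\simeq S^2$. In the {\it negative} chart $J$ is one of the $I_w$, so $w$ is the same for all $v$.

\begin{Lem}\label{lem:enough}
There are a finite set $\mathcal{A}$ of primitive vectors and a finite set $\mathcal{B}$ of pairs \eqref{eq:doublets} such that:
\begin{enumerate}
\item a real quadratic form on $\Gamma_\R$ which vanishes on $\mathcal{A}$ is zero;
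\item for every character $\chi$ of $T[2]$, no non-zero quartic form on $\R^3$ vanishes at the vectors $w$, in the positive chart, of all the pairs in $\mathcal{B}$ with character $\chi$.
\end{enumerate}
\end{Lem}

\begin{proof}
By finite dimensionality, it suffices to prove this for the sets of all primitive vectors and all pairs. If $v,v'$ is an $\cO$-basis, then the vectors of $v+2\cO v'$ are primitive, and they are Zariski dense in the real affine plane $v+\C v'$. A quadratic form vanishing on them vanishes on $\C v'$. The union of these lines is dense, which gives (i). Also, the $w$ of these vectors are Zariski dense in $S^2$. Every non-zero class in $\Gamma/2\Gamma$ contains a primitive $v$ by the Chinese remainder theorem, and the second pair in \eqref{eq:doublets} covers the trivial character. This gives (ii).
\end{proof}

\subsection{The limit of the spectral map}

For $k\in\mathcal{A}$, let $\lambda_k$ be the eigenvalue near $\gamma_0(k)$. For $(k,k')\in\mathcal{B}$, let $d_{k,k'}$ be the difference of the two eigenvalues near $\gamma_0(k)$. These eigenvalues occupy fixed positions in the ordered spectrum, which are the same in both charts. In each chart, we define
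\[
\Phi^\pm_\epsilon(y,z):=\Bigl(\frac{V-V_0}{\epsilon^2},\ \Bigl(\frac{\lambda_k-\gamma_0(k)}{\epsilon^2}\Bigr)_{\mathcal{A}},\ \Bigl(\frac{d_{k,k'}^2}{\epsilon^4}\Bigr)_{\mathcal{B}}\Bigr),
\]
evaluated at the point $(\gamma_0+\epsilon^2y,\epsilon z)$, whenever it belongs to $\cT^o$. We also put
\[
\Phi_0^\pm(y,z):=\Bigl(-\frac{V_0}2\tr_{\gamma_0}y,\ \Bigl(y(k)+\frac{\gamma_0(k)|z|^2}{8V_0}\Bigr)_{\mathcal{A}},\ \Bigl((y(k)-y(k'))^2+\frac{\gamma_0(k)^2}{4V_0^2}Q_{k,k'}(z)^2\Bigr)_{\mathcal{B}}\Bigr).
\]
If $L^\circ$ is the trace free part of the matrix of $\Delta$ for a double eigenvalue, then $d_{k,k'}^2=2\tr(L^\circ L^\circ)$. This is a smooth function, with derivative $4\tr(L^\circ B_\xi)$ along $\xi$. Hence Theorem \ref{thm:asymp} gives
\begin{equation}\label{eq:C1}
\Phi^\pm_{\epsilon_n}(x_n)\to\Phi_0^\pm(x),\qquad d\Phi^\pm_{\epsilon_n}(x_n)\to d\Phi^\pm_0(x)
\end{equation}
whenever $\epsilon_n\to0$ and $x_n=(y_n,z_n)\to x$ with all $z_{n,p}\ne0$.

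Let $\mathcal{G}$ be the finite group generated by the sign changes of the individual $z_p$ and the translations $(z_p)\mapsto(z_{p+p_0})$ with $p_0\in T[2]$. These are induced by the reflections in the $\delta_p$ and by the translations of $K$, which are elements of $O^+(\Lambda)$. So $\mathcal{G}$ preserves isometry classes.

\begin{Prop}\label{prop:model}
Both maps $\Phi_0^\pm$ vanish only at the origin. There is a point $x_0=(0,z)$, with all $z_p\ne0$, such that:
\begin{enumerate}
\item the fiber of $\Phi_0^+$ through $x_0$ is $\mathcal{G}x_0$;
\item $d\Phi_0^+(x_0)$ is injective;
\item $\Phi_0^+(x_0)$ is not in the image of $\Phi_0^-$.
\end{enumerate}
\end{Prop}

\begin{proof}
By Lemma \ref{lem:enough}(i), the first two groups of components of $\Phi_0^\pm$ determine $\tr_{\gamma_0}y$ and $y+\frac{|z|^2}{8V_0}\gamma_0$ linearly. Hence they determine $|z|^2$ and $y$, which gives the first assertion. The third group then determines the numbers $Q_{k,k'}(z)^2$.

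For a character $\chi$, put
\[
Z_\chi:=\sum_p\chi(p)\,z_p{}^tz_p,\qquad Q_\chi(w):=(\tr Z_\chi)|w|^2-{}^twZ_\chi w .
\]
The linear map $Z_\chi\mapsto Q_\chi$ is invertible, and $Q_{k,k'}(z)=Q_\chi(w)$ for the character and the vector of the pair. Consider also the finitely many functions $f=\frac1{16}\sum_\chi\sigma_\chi\chi$ on $T[2]$, with signs $\sigma_\chi=\pm1$. We choose $z$ so that
\begin{itemize}
\item every $z_p$ is non-zero,
\item no $Z_\chi$ is a scalar matrix, and
\item $\sum_pf(p)z_p{}^tz_p$ has rank at least $2$ for every such $f$ which is non-zero at two or more points.
\end{itemize}
These are finitely many non-empty Zariski open conditions.

Suppose that $\Phi_0^+(y',z')=\Phi_0^+(x_0)$. Then $y'=0$, and Lemma \ref{lem:enough}(ii) gives $Q'^2_\chi=Q_\chi^2$ identically. So $Z'_\chi=\sigma_\chi Z_\chi$ for some signs, and Fourier inversion yields
\[
z'_p{}^tz'_p=\sum_{p'}f(p+p')\,z_{p'}{}^tz_{p'} .
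\]
For $p=0$ the left hand side has rank at most $1$, so $f$ is supported at one point $p_0$. Its value there is $\pm1$, and it is $+1$ by positivity. Thus $z'_p=\pm z_{p+p_0}$ for all $p$. Since $\Phi_0^+$ is $\mathcal{G}$-invariant, this proves (i).

In the same way, a vector $(\dot y,\dot z)$ in the kernel of $d\Phi_0^+(x_0)$ has $\dot y=0$ and $Q_\chi\dot Q_\chi=0$ identically. As $Q_\chi\ne0$, every $\dot Z_\chi$ vanishes. So $\dot z_p{}^tz_p+z_p{}^t\dot z_p=0$ for all $p$, whence $\dot z=0$. This proves (ii).

In the negative chart, $Q_{k,k'}$ depends only on the character of the pair. If (iii) failed, Lemma \ref{lem:enough}(ii) would make $Q_\chi(w)^2$ a multiple of $|w|^4$. Then $Z_\chi$ would be scalar, contrary to our choice.
\end{proof}

\subsection{Spectrally determined K3 surfaces}

For a large integer $N$, let $\mathcal{U}_N\subset\cM^o$ be the image of the subset
\[
\bigl\{(\gamma_0+\epsilon^2y,\epsilon z)\ \big|\ 0<\epsilon<1/N,\ |(y,z)-x_0|<1/N\bigr\}
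\]
of the positive chart. It is open and non-empty.

\begin{Thm}\label{thm:main}
For $N$ large enough, a Ricci-flat K3 surface with the same volume and the same first $N$ eigenvalues as a member of $\mathcal{U}_N$ is isometric to that member.
\end{Thm}

\begin{proof}
Suppose not. Then there are $\epsilon_n\to0$ and $x_n\to x_0$, giving K3 surfaces $X_n$, and Ricci-flat K3 surfaces $Y_n$ not isometric to $X_n$, with the same volume and the same first $n$ eigenvalues. In particular, the volume and each eigenvalue of $Y_n$ converge to those of $K$.

By Lemma \ref{lem:compact}, a subsequence of $Y_n$ converges in $\cM$, and the limit orbifold is isospectral to $K$. By Lemmas \ref{lem:orbifold} and \ref{lem:torus}, it is $K$ with one of its two orientations. Hence $Y_n$ is represented by points $(\gamma_n',\zeta_n')\to(\gamma_0,0)$ in one of the two charts.

We next compare the scales. Put $\epsilon'_n:=(|\gamma_n'-\gamma_0|+|\zeta'_n|^2)^{1/2}$, and suppose that $\epsilon_n/\epsilon_n'\to0$ along a subsequence. The values $\Phi^+_{\epsilon_n}(x_n)$ are bounded, so the value of $\Phi^\pm_{\epsilon'_n}$ for $Y_n$ tends to $0$. By \eqref{eq:C1}, the map $\Phi_0^\pm$ then has a zero with $|y|+|z|^2=1$. This contradicts Proposition \ref{prop:model}. Thus $\epsilon_n'\le C\epsilon_n$.

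We can therefore write $(\gamma_n',\zeta'_n)=(\gamma_0+\epsilon_n^2y_n',\epsilon_nz_n')$ and assume that $x_n'=(y'_n,z_n')$ converges to some $x'$. For large $n$ we have $\Phi^\pm_{\epsilon_n}(x_n')=\Phi^+_{\epsilon_n}(x_n)$, so $\Phi_0^\pm(x')=\Phi^+_0(x_0)$. By Proposition \ref{prop:model}(iii) and (i), the chart is the positive one and $x'\in\mathcal{G}x_0$. After applying an element of $\mathcal{G}$, we may assume that $x'=x_0$.

Since $Y_n$ and $X_n$ are not isometric, $x_n'\ne x_n$. Let $\xi$ be a limit of the unit vectors $\xi_n:=(x_n'-x_n)/|x'_n-x_n|$. Then \eqref{eq:C1} gives
\[
0=\int_0^1d\Phi^+_{\epsilon_n}\bigl(x_n+t(x_n'-x_n)\bigr)\,\xi_n\,dt\ \longrightarrow\ d\Phi_0^+(x_0)\,\xi ,
\]
which contradicts Proposition \ref{prop:model}(ii).
\end{proof}

\section{Generic K3 surfaces case}\label{sec:generic}

\begin{Thm}\label{thm:generic}
There is a closed subset of measure zero in $\cM^o$ such that every point outside it shares its $\Spec^0$ with only finitely many points of $\cM^o$.
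\end{Thm}

\begin{proof}
For integers $j\ge3$, put $h_j:=\operatorname{Tr}(1+\Delta)^{-j}$. These functions determine $\Spec^0$, and they are real analytic on $\cT^o$. Indeed, $(1+\Delta)^{-1}\colon L^2\to H^2$ is locally an analytic family by Fact \ref{fac:moduli}(iv), and in dimension $4$ the inclusion $H^2\to L^2$ lies in the Schatten class of exponent $3$.

Let $\mathcal{S}\subset\cT^o$ be the closed set where the $dh_j$ do not span the cotangent space. We claim that $\mathcal{S}\ne\cT^o$. Otherwise, take a point in the preimage of $\mathcal{U}_N$ at which their span has the largest dimension attained on that preimage. By the constant rank theorem, all the $h_j$ are constant on a submanifold of positive dimension through this point. This contradicts Theorem \ref{thm:main}, since the orbits of $O^+(\Lambda)$ are discrete. As $\cT^o$ is connected, $\mathcal{S}$ lies in the zero set of a non-zero analytic function and has measure zero.

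Let $\mathcal{S}'\supset\mathcal{S}$ be the set of points of $\cT^o$ which are isospectral to a point of $\mathcal{S}$. Near a point outside $\mathcal{S}$, some $58$ of the functions $h_j$ form a local diffeomorphism $h$. There $\mathcal{S}'$ is contained in $h^{-1}(h(\mathcal{S}))$, and $h(\mathcal{S})\subset\R^{58}$ has measure zero. So $\mathcal{S}'$ has measure zero.

It is also closed. Suppose that $P_n\to P$ in $\cT^o$ and that $P_n$ is isospectral to $P'_n\in\mathcal{S}$. By Lemma \ref{lem:compact} and the $O^+(\Lambda)$-invariance of $\mathcal{S}$, we may assume that $P_n'$ converges in $\cT$. The limit is isospectral to $P$. It lies in $\cT^o$ by Lemma \ref{lem:orbifold}, and hence in $\mathcal{S}$.

The same argument shows that every isospectral class in $\cM^o$ is compact. The class of a point outside $\mathcal{S}'$ does not meet $\mathcal{S}$, so it is also discrete. Therefore it is finite, and the image of $\mathcal{S}'$ in $\cM^o$ is the required subset.
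\end{proof}

\end{document}
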